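\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ab}{\textsc{ab}}
\newcommand{\wb}{\textsc{wb}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\sY}{\mathsf{Y}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title{Heisenberg models and mean-field theory on arbitrary graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the worst-case order of the error in the mean-field approximation to the free energy of a quantum spin system. For $n$ spins whose pair interactions, multiplied by the inverse temperature, have total squared Hilbert--Schmidt norm $\kappa$, the error is at most an absolute constant times $\kappa\log(1+\sqrt{n/\kappa})$. The graph, the signs and the external fields are arbitrary, and many-body terms can be included. As a consequence, the two-block free energy formulas of Bj\"ornberg, Rosengren and Ryan extend to graphs of degree $D$ with the optimal error $(\log D)/D$. We also characterise the bipartite graphs on which their two models have equal free energy, and obtain the optimal error $D^{-1/2}$ for product approximations of the ground-state energy.
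\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and results}

The molecular field theory of Weiss replaces the neighbours of a spin by their average. In variational form, it amounts to computing the free energy with product states only. This always gives a one-sided bound, which is expected to be accurate when each spin has many neighbours. The subject of this paper is how accurate it is.

On the complete graph the approximation becomes exact in the limit. General results of this kind go back to Fannes, Spohn and Verbeure \cite{FSV} and to Raggio and Werner \cite{RW}. The spin-$\frac12$ Heisenberg ferromagnet was solved by T\'oth \cite{Toth} and Penrose \cite{Pen}, and the interchange model, its analogue for higher spin, by Bj\"ornberg \cite{Bjo}. Bj\"ornberg, Rosengren and Ryan \cite{BRR} split the vertices into two blocks, coupled either by transpositions or by singlet projections. They computed both free energies by Schur--Weyl duality, found them to be equal, and asked whether the equality persists on arbitrary bipartite graphs. Their method needs full permutation symmetry within each block.

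Without symmetry, most is known for classical spins. Consider an Ising model on $n$ sites, and let $\kappa$ be the sum of its squared couplings. Basak and Mukherjee \cite{BM} proved that the error in $\log Z$ is $o(n)$ if $\kappa=o(n)$. After work of Jain, Koehler and Mossel \cite{JKM}, the bound $O(n^{2/3}\kappa^{1/3})$ was obtained by Jain, Koehler and Risteski \cite{JKR} and by Eldan \cite{Eld}. Eldan's bounds are much better for couplings of low rank. Augeri \cite{Aug} then proved $O(\sqrt{n\kappa})$, which on a $D$-regular graph with couplings of size $1/D$ is $O(D^{-1/2})$ per site. Under additional hypotheses, Deb and Mukherjee \cite{DM} obtained $O(1/D)$ for Ising ferromagnets. Biskup and Chayes \cite{BC} proved related bounds for reflection positive classical models on $\ZZ^d$.

For quantum spins, Brand\~ao and Harrow \cite{BH} proved that product states give the ground-state energy of a $D$-regular graph up to $O(D^{-1/3})$ per edge. Bergamaschi \cite{Ber} extended this to positive temperature and to irregular graphs; see also \cite{BCGW} for dense graphs. To our knowledge the exponent $\frac13$ has not been improved since, and it is the one used in the recent work \cite{BW}.

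Our results come in several parts. Theorem \ref{thm:main} bounds the error for any quantum spin system with few-body interactions, and Theorem \ref{thm:sharp} shows that the bound is optimal. In the $D$-regular setting it replaces both $D^{-1/3}$ and Augeri's $D^{-1/2}$ by $(\log D)/D$, so it appears to be new even for the Ising model. Theorems \ref{thm:twoblock} and \ref{thm:regular} carry the free energy formulas of \cite{BRR} over to general graphs. Theorem \ref{thm:equality} answers the question from \cite{BRR} mentioned above, and Theorem \ref{thm:ground} concerns ground states.

\subsection{Free energy}

Let $r,k\geq2$, and consider a Hamiltonian
\be\label{eq:H}
H=\sum_{I\subseteq\{1,\dots,n\},\ 1\leq|I|\leq k}h_I
\qquad\text{acting on }(\CC^r)^{\otimes n},
\ee
where $h_I$ is Hermitian and acts on the factors in $I$. We write $\|h_I\|_2^2=\tr h_I^2$, with the trace taken over those factors only. For $\beta>0$ let $Z=\tr e^{-\beta H}$ and
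\be\label{eq:Psi}
\Psi=\max_{x_1,\dots,x_n}\Big(\sum_{i=1}^nS(x_i)-\beta\tr[H\,x_1\otimes\dots\otimes x_n]\Big).
\ee
Here the $x_i$ are $r\times r$ density matrices and $S(x)=-\tr x\log x$. The error $\log Z-\Psi$ will be measured in terms of
\be\label{eq:kappa}
\kappa=\kappa(\beta H)=\beta^2\sum_{|I|\geq2}n^{|I|-2}\|h_I\|_2^2,
\qquad
\cE_n(\kappa)=\kappa\log\big(1+\sqrt{n/\kappa}\big),
\ee
with $\cE_n(0)=0$. The one-body terms do not enter $\kappa$. For pair interactions, $\kappa=\beta^2\sum_{i<j}\|h_{ij}\|_2^2$.

\begin{theorem}\label{thm:main}
There is a constant $C_k$, depending only on $k$, such that for all $n$, $r$, $\beta$ and all Hamiltonians \eqref{eq:H},
\[
0\leq\log Z-\Psi\leq C_k\,\cE_n(\kappa).
\]
If $\kappa\leq k^{-5}$, then also $\log Z-\Psi\leq C_k\kappa$.
\end{theorem}

Note that $\cE_n(\kappa)\leq\sqrt{n\kappa}$, and that $\cE_n(\kappa)$ is much smaller than this when $\kappa\ll n$. For example, if $\|h_I\|_2=O(n^{1-|I|})$, then $\kappa=O(1)$ and the error is $O(\log n)$ at every temperature. This covers the multi-block models of \cite[Section 5]{BRR}, as well as dense models with no symmetry at all.

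Both bounds in Theorem \ref{thm:main} are attained up to the constant.

\begin{theorem}\label{thm:sharp}
There is an absolute constant $c_0>0$ with the following property. For all $n,r\geq2$ and $\kappa>0$ there is a Hamiltonian \eqref{eq:H} with $k=2$ and $\kappa(\beta H)\leq\kappa$ such that
\[
\log Z-\Psi\geq
\begin{cases}
c_0\,\cE_n(\kappa),&\kappa\geq36,\\
c_0\,\kappa,&\kappa<36.
\end{cases}
\]
\end{theorem}

We do not determine the best constants, nor the value of $\kappa$ between $k^{-5}$ and $36$ at which the logarithm first appears. For very irregular graphs the following simpler estimate is useful. It holds for every labelling of the sites.

\begin{proposition}\label{prop:local}
If $k=2$, then
\[
\log Z-\Psi\leq\sqrt3\,\beta\sum_{j=1}^n\Big(\sum_{i<j}\|h_{ij}\|_2^2\Big)^{1/2}.
\]
\end{proposition}

\subsection{Two-block models}

Let $A=\{1,\dots,m\}$ and $B=\{m+1,\dots,n\}$ be non-empty, and put $\rho=m/n$ and $\rho'=1-\rho$. Let $T_{ij}$ exchange the factors $i$ and $j$, and let $Q_{ij}$ act on them as $|\Omega\rangle\langle\Omega|$, where $\Omega=\sum_{\alpha=1}^r e_\alpha\otimes e_\alpha$. For a real symmetric $n\times n$ matrix $J$, define
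\be\label{eq:models}
H^\ab=-\sum_{i<j}J_{ij}T_{ij},\qquad
H^\wb=-\sum_{\substack{i<j\\ \text{same block}}}J_{ij}T_{ij}-\sum_{i\in A,\,j\in B}J_{ij}Q_{ij}.
\ee
The partition functions are denoted $Z^\ab$ and $Z^\wb$. Up to unitary equivalence, $Q_{ij}$ may be replaced here by $r$ times the singlet projection \cite[Appendix B]{BRR}. For both models $\kappa=\beta^2r^2\sum_{i<j}J_{ij}^2$.

The models of \cite{BRR} have $J=J^0$, where $J^0$ has entries $a/n$ on $A\times A$, $b/n$ on $B\times B$, and $c/n$ elsewhere. We say that $J$ has \emph{type} $(a,b,c)$ if $J-J^0$ annihilates the indicator vectors of $A$ and $B$. This prescribes only the total coupling of each site to each block. Let
\be\label{eq:Phi}
\Phi_\beta(a,b,c)=\max_{p,p'}\Big(\rho S(p)+\rho'S(p')
+\tfrac\beta2\big(a\rho^2|p|^2+b\rho'^2|p'|^2+2c\rho\rho'\,p\cdot p'\big)\Big),
\ee
where $p,p'$ are probability vectors of length $r$ and $S$ is their Shannon entropy.

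\begin{theorem}\label{thm:twoblock}
For every $J$ we have $|\log Z^\ab-\log Z^\wb|\leq C_2\,\cE_n(\kappa)$. Suppose further that $J$ has type $(a,b,c)$ and that one of the following holds:
\begin{enumerate}
\item[(i)] $J_{ij}\geq0$ within the blocks, and the $J_{ij}$ between the blocks are all non-negative or all non-positive;
\item[(ii)] the largest eigenvalue of $\beta(J-J^0)$ is at most $2$.
\end{enumerate}
Then, for $\#\in\{\ab,\wb\}$,
\[
\big|\log Z^\#-n\Phi_\beta(a,b,c)\big|\leq C_2\,\cE_n(\kappa)+\tfrac\beta2\sum_i|J_{ii}|.
\]
\end{theorem}

Case (i) needs no expansion or connectivity, and case (ii) allows any signs of $a,b,c$. Taking $J=J^0$ in (ii) recovers Theorems 1.1 and 1.2 of \cite{BRR}, with error $O(\log n)$ in $\log Z$. (The formula there is written in the variables $\rho p$ and $\rho'p'$, and exceeds \eqref{eq:Phi} by the constant $-\rho\log\rho-\rho'\log\rho'$. The value $\log r$ at $\beta=0$ shows that \eqref{eq:Phi} is the correct normalisation. The maximisers are unaffected.) The limit on graphs of diverging degree could also be deduced from \cite{Ber}, but only with error $D^{-1/3}$ per site.

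\subsection{Bipartite graphs}

Let $G$ be a bipartite graph with parts $A,B$, edge set $E\neq\varnothing$ and average degree $D=2|E|/n$. Fix $c\neq0$, and put
\be\label{eq:bip}
J_{ij}=\frac{c}{2D}\ \text{ if }ij\in E,\qquad J_{ij}=0\ \text{ otherwise}.
\ee
For $G=K_{D,D}$ this is the model of \cite{BRR} with $a=b=0$ and $\rho=\frac12$.

\begin{theorem}\label{thm:regular}
Fix $r$, $\beta$ and $c\neq0$. There are $c',C'>0$ with the following property. If $G$ is $D$-regular and distinct vertices have at most $q$ common neighbours, where $1\leq q\leq D$, then for both models
\[
\frac{c'}D\leq\frac1n\log Z^\#-\Phi_\beta(0,0,c)\leq\frac{C'}D\Big(1+\sqrt{q/D}\,\log D\Big).
\]
If the uniform vectors do not maximise \eqref{eq:Phi} and $G=K_{D,D}$, then the middle expression is at least $(\log D)/(8D)$ for all large $D$.
\end{theorem}

Thus the error always lies between the orders $1/D$ and $(\log D)/D$, and both occur. Hypercubes and even tori $(\ZZ/L\ZZ)^d$ have $q\leq2$. For them the error has exact order $1/d$, uniformly in the volume and at every fixed temperature, including the mean-field critical one. The hypothesis in the last sentence of the theorem means $\beta>\beta_{\mathrm c}$ in the notation of \cite[Proposition 1.3]{BRR}.

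Next we allow arbitrary degrees. Let $E_L$ be the set of edges whose two endpoints both have degree at most $L$.

\begin{theorem}\label{thm:equality}
Fix $r\geq2$ and $c\neq0$. For any sequence of bipartite graphs with couplings \eqref{eq:bip}, the following are equivalent:
\begin{enumerate}
\item $\frac1n(\log Z^\ab-\log Z^\wb)\to0$ for every $\beta>0$;
\item $|E_L|/|E|\to0$ for every fixed $L$.
\end{enumerate}
\end{theorem}

For regular graphs, (2) says that $D\to\infty$. In particular, the equality found in \cite{BRR} fails at low temperature on $\ZZ^d$, for every $d$ and $r$.

\subsection{Ground-state energy}

Let $\lambda_{\min}$ be the lowest eigenvalue of $H$, and $\lambda_{\mathrm{prod}}$ the lowest energy of a product state.

\begin{theorem}\label{thm:ground}
For every Hamiltonian \eqref{eq:H},
\[
\lambda_{\mathrm{prod}}-\lambda_{\min}\leq C_k\Big(\sum_{|I|\geq2}n^{|I|-1}\|h_I\|_2^2\Big)^{1/2}.
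\]
If $k=2$ and the pair terms have operator norm at most $1$ and lie on the edges $E$ of a graph of average degree $D$, then
\[
\lambda_{\mathrm{prod}}-\lambda_{\min}\leq\sqrt6\,r\,|E|/\sqrt D.
\]
For $r=2$ and $D$ a power of $2$, there is such a Hamiltonian on $K_{D,D}$ with $\lambda_{\mathrm{prod}}-\lambda_{\min}\geq\frac3{16}|E|/\sqrt D$.
\end{theorem}

For comparison, the bound of \cite{BH} for regular graphs is $12|E|(r^2\log r/D)^{1/3}$. For $M$ bounded $k$-body terms and fixed $r$, the bound of \cite{Ber} is $O(n^{(k-1)/3}M^{2/3})$ and ours is $O(n^{(k-1)/2}M^{1/2})$. Ours is smaller when $M\gg n^{k-1}$, which is the range where either improves on the trivial bound $O(M)$.

\subsection{Method}

We produce product states by measuring sites and conditioning on the outcomes. This idea is due to Brand\~ao and Harrow \cite{BH}, who built on the correlation rounding of Raghavendra and Tan \cite{RT}. That it does not lose entropy was used in \cite{BCGW,Ber}. Our estimator of a one-site state is the one used for classical shadows \cite{HKP}. Lemma \ref{lem:cov} is an analogue of a covariance bound of Eldan \cite{Eld}, and we prove it by comparison with a suboptimal estimator, as El Alaoui and Montanari do in \cite{EM}.

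There are two further ingredients. First, we measure \emph{every} site, and assign to it the state it had just before it was measured. No site is discarded, and the errors are martingale differences. Second, we use a random order and compare the resulting product state with its conditional expectations at dyadic times. These are themselves competitors in \eqref{eq:Psi}, so strong concavity of the entropy forces them to be close to it. Each dyadic scale then costs $O(\kappa)$.

\section{The free energy}\label{sec:FE}

In this section we prove Theorem \ref{thm:main} and Proposition \ref{prop:local}. The letter $C$ denotes constants that depend only on $k$.

Let $\cM$ be the real space of Hermitian $r\times r$ matrices, with inner product $\langle x,y\rangle=\tr xy$, and let $\cD\subset\cM$ be the set of density matrices. We write $|\cdot|$ for the Euclidean norm on $\cM$, on $\cM^n$ and on their tensor powers. We write $\|\cdot\|_2$ for the Hilbert--Schmidt norm of a linear map. Note that $|x|\leq1$ on $\cD$. Put
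\[
u(x)=-\beta\sum_I\tr\Big[h_I\bigotimes_{i\in I}x_i\Big]\quad(x\in\cM^n),\qquad
F(x)=u(x)+\sum_iS(x_i)\quad(x\in\cD^n),
\]
so that $\Psi=\max F$.

The Gibbs variational principle states that $\log Z$ is the maximum of $S(\omega)-\beta\tr\omega H$ over all states $\omega$, attained at the Gibbs state. In particular $\log Z\geq\Psi$. We also use two facts about the relative entropy $S(\cdot\|\cdot)$; see \cite[Chapter 5]{Wat}. It does not increase under quantum channels, and it satisfies Pinsker's inequality $S(x\|y)\geq\frac12\|x-y\|_1^2$. A traceless $v\in\cM$ has $\|v\|_1^2\geq2|v|^2$, so $S(x\|y)\geq|x-y|^2$. Hence a random $x\in\cD$ taking finitely many values satisfies
\be\label{eq:concave}
S(\EE x)-\EE S(x)=\EE S(x\|\EE x)\geq\EE|x-\EE x|^2.
\ee

\subsection{Sequential measurement: proof of Proposition \ref{prop:local}}

The following standard lemma is proved in Appendix \ref{sec:app}.

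\begin{lemma}\label{lem:povm}
There are finitely many positive semidefinite matrices $M_\alpha\in\cM$ with sum $1$, and matrices $\hat M_\alpha\in\cM$ of trace $1$, such that
\begin{align}
\sum_\alpha\langle M_\alpha,x\rangle\hat M_\alpha&=x&&\text{for }x\in\cM,\label{eq:unbiased}\\
\sum_\alpha\langle M_\alpha,x\rangle\langle v,\hat M_\alpha\rangle^2&\leq3|v|^2&&\text{for }x\in\cD\text{ and traceless }v\in\cM.\label{eq:variance}
\end{align}
\end{lemma}

Let $\omega=e^{-\beta H}/Z$. Let $(\alpha_1,\dots,\alpha_n)$ be random with law $\tr[\omega\,M_{\alpha_1}\otimes\dots\otimes M_{\alpha_n}]$, and put $X_i=\hat M_{\alpha_i}$. Applying \eqref{eq:unbiased} in each factor gives $\EE\,X_1\otimes\dots\otimes X_n=\omega$. Hence
\be\label{eq:energy}
\EE u(X)=-\beta\tr\omega H.
\ee
Write $\omega_{\leq i}$ for the marginal of $\omega$ on the first $i$ sites. Let $\sigma_i\in\cD$ be the state of site $i$ given the earlier outcomes, that is, the normalisation of
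\[
\tr_{1,\dots,i-1}\big[(M_{\alpha_1}\otimes\dots\otimes M_{\alpha_{i-1}}\otimes1)\,\omega_{\leq i}\big].
\]
Given $\alpha_1,\dots,\alpha_{i-1}$, the outcome $\alpha_i$ has law $\langle M_\alpha,\sigma_i\rangle$. By \eqref{eq:unbiased},
\[
\xi_i=X_i-\sigma_i
\]
is therefore a martingale difference sequence of traceless matrices.

\begin{lemma}\label{lem:entropy}
Let $\gamma=\Psi-\EE F(\sigma)$. Then $\gamma\geq0$ and
\be\label{eq:basic}
\log Z-\Psi\leq\EE[u(X)-u(\sigma)]-\gamma.
\ee
\end{lemma}

\begin{proof}
The first claim holds because $\sigma\in\cD^n$. The relative entropy of $\omega_{\leq i}$ with respect to $\omega_{\leq i-1}\otimes\frac1r$ is $\log r-S(\omega_{\leq i})+S(\omega_{\leq i-1})$. After the first $i-1$ sites of both states are measured, it is $\log r-\EE S(\sigma_i)$. By monotonicity,
\[
S(\omega_{\leq i})-S(\omega_{\leq i-1})\leq\EE S(\sigma_i).
\]
Summing over $i$ gives $S(\omega)\leq\EE\sum_iS(\sigma_i)$. Now use $\log Z=S(\omega)+\EE u(X)$, which follows from \eqref{eq:energy}.
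\end{proof}

\begin{lemma}\label{lem:chaos}
Let $j\geq1$, and let $L_{i_1\dots i_j}$ be deterministic linear maps from $\cM^{\otimes j}$ to a Euclidean space. Then
\[
W=\sum_{i_1<\dots<i_j}L_{i_1\dots i_j}(\xi_{i_1}\otimes\dots\otimes\xi_{i_j})
\]
satisfies $\EE W=0$ and $\EE|W|^2\leq3^j\sum_{i_1<\dots<i_j}\|L_{i_1\dots i_j}\|_2^2$.
\end{lemma}

\begin{proof}
Grouping the terms by their last index gives $W=\sum_i\Lambda_i\xi_i$, where the linear map $\Lambda_i$ depends only on $\alpha_1,\dots,\alpha_{i-1}$. These summands are centred and orthogonal. Since $\xi_i$ is traceless, \eqref{eq:variance} shows that the conditional second moment of $\langle v,\xi_i\rangle$ is at most $3|v|^2$ for every $v\in\cM$. Applying this to each coordinate of $\Lambda_i\xi_i$ gives $\EE|W|^2\leq3\sum_i\EE\|\Lambda_i\|_2^2$. For $j=1$ this is the claim. For $j>1$, each $\Lambda_i$ is a sum of the same form of order $j-1$, with values in a space of linear maps, and we use induction.
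\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local}]
Define $L_{ij}:\cM\to\cM$ by $\langle L_{ij}x,y\rangle=\tr[h_{ij}\,x\otimes y]$, so that $\|L_{ij}\|_2=\|h_{ij}\|_2$. We have $\EE X_i=\EE\sigma_i$, and $\EE\,X_i\otimes X_j=\EE\,X_i\otimes\sigma_j$ for $i<j$. Thus
\[
\EE[u(X)-u(\sigma)]=-\beta\sum_j\EE\Big\langle\sum_{i<j}L_{ij}\xi_i,\sigma_j\Big\rangle
\leq\beta\sum_j\EE\Big|\sum_{i<j}L_{ij}\xi_i\Big|.
\]
The result follows from Lemmas \ref{lem:entropy} and \ref{lem:chaos}.
\end{proof}

\subsection{Measuring in random order}

Let $\tau_1,\dots,\tau_n$ be independent and uniform on $(0,1)$, and independent of the outcomes $\alpha_i$. From now on, $\sigma_i$ and $\xi_i$ are defined with the sites ordered by increasing $\tau_i$. The variables $X_i$ do not depend on the order. Lemma \ref{lem:chaos} holds conditionally on $\tau$, with the sites in this order. Lemma \ref{lem:entropy} remains true after averaging over $\tau$, and $\gamma$ now denotes the averaged quantity.

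For $t\in[0,1]$, let $\cF_t$ be generated by all of $\tau$ and by the outcomes $\alpha_i$ with $\tau_i\leq t$. Put
\[
\mu(t)=\EE[\sigma\mid\cF_t]\in\cD^n,\qquad
\Delta(t)=\sigma-\mu(t),\qquad
\delta(t)=\big(\EE|\Delta(t)|^2\big)^{1/2}.
\]
Since $\EE|\Delta(t)|^2\leq\EE|\sigma|^2$, we have $\delta(t)\leq\sqrt n$.

\begin{lemma}\label{lem:cov}
For deterministic $v\in\cM^n$ and $0<t\leq1$, we have $\EE\langle v,\Delta(t)\rangle^2\leq6|v|^2/t$.
\end{lemma}

\begin{proof}
Each $\Delta_i(t)$ is traceless, so we may assume that each $v_i$ is traceless. The variable $Y=t^{-1}\sum_{i:\tau_i\leq t}\langle v_i,X_i\rangle$ is $\cF_t$-measurable. By the independence of $\tau$ and $X$, and by \eqref{eq:variance},
\[
\EE\big(Y-\langle v,X\rangle\big)^2=\frac{1-t}t\sum_i\EE\langle v_i,X_i\rangle^2\leq\frac{1-t}t\,3|v|^2.
\]
Lemma \ref{lem:chaos} gives $\EE\langle v,X-\sigma\rangle^2\leq3|v|^2$. Hence $\EE(Y-\langle v,\sigma\rangle)^2\leq6|v|^2/t$. The conditional expectation $\langle v,\mu(t)\rangle$ approximates $\langle v,\sigma\rangle$ in $L^2$ at least as well as $Y$ does.
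\end{proof}

Call $\nu\geq0$ \emph{admissible} if there is a positive semidefinite operator $R$ on $\cM^n$ with $\tr R\leq\nu$ such that the Hessian of $u$ satisfies
\be\label{eq:admissible}
u''(z)[y,y]\leq|y|^2+\langle y,Ry\rangle\qquad\text{for all }z\in\cD^n,\ y\in\cM^n.
\ee

\begin{lemma}\label{lem:stability}
If $\nu$ is admissible, then $\delta(t)^2\leq2\gamma+6\nu/t$ for $0<t\leq1$, and $\delta(0)^2\leq2\gamma+n\nu$.
\end{lemma}

\begin{proof}
Write $\mu=\mu(t)$ and $\Delta=\Delta(t)$. Applying \eqref{eq:concave} conditionally on $\cF_t$ gives
\[
\EE\sum_iS(\mu_i)\geq\EE\sum_iS(\sigma_i)+\delta(t)^2.
\]
Next expand $u$ to second order along the segment from $\mu$ to $\sigma$, which lies in $\cD^n$. The linear term has mean zero, since $\EE[\Delta\mid\cF_t]=0$. By \eqref{eq:admissible},
\[
\EE u(\mu)\geq\EE u(\sigma)-\tfrac12\delta(t)^2-\tfrac12\EE\langle\Delta,R\Delta\rangle.
\]
Adding the two inequalities and using $F(\mu)\leq\Psi$, we get
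\[
\delta(t)^2\leq2\gamma+\EE\langle\Delta,R\Delta\rangle.
\]
The last term is at most $\nu\,\delta(t)^2\leq n\nu$. For $t>0$ it is also at most $6\nu/t$, by Lemma \ref{lem:cov} applied to the eigenvectors of $R$.
\end{proof}

To estimate the energy, we write
\[
u(x)=\sum_{s=1}^k\langle U_s,x^{\otimes s}\rangle
\]
with symmetric tensors $U_s\in(\cM^n)^{\otimes s}$. The block $(i_1,\dots,i_s)$ of $U_s$ is zero if two indices coincide. Otherwise it is $-\beta h_{\{i_1,\dots,i_s\}}/s!$, with the tensor factors in that order. Thus
\be\label{eq:U}
\sum_{s=2}^kn^{s-2}|U_s|^2\leq\kappa.
\ee
We write $U_s[y^{\otimes j}]\in(\cM^n)^{\otimes(s-j)}$ for the contraction of $j$ factors with $y$.

\begin{lemma}\label{lem:energy}
We have
\[
\EE[u(X)-u(\sigma)]\leq C\sqrt\kappa\,\Big(\frac{\delta(0)}{\sqrt n}+\sum_{l\geq1}2^{-l/2}\delta(2^{-l})\Big).
\]
\end{lemma}

\begin{proof}
Since $X=\sigma+\xi$,
\be\label{eq:expand}
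u(X)-u(\sigma)=\sum_{s=1}^k\sum_{j=1}^s\binom sj\big\langle U_s[\xi^{\otimes j}],\sigma^{\otimes(s-j)}\big\rangle.
\ee
As $U_s$ is symmetric and vanishes on repeated indices, $U_s[\xi^{\otimes j}]$ is $j!$ times a sum over $j$-tuples of sites in increasing order of $\tau$. Lemma \ref{lem:chaos} gives
\be\label{eq:chaosU}
\EE\big[U_s[\xi^{\otimes j}]\mid\cF_0\big]=0,\qquad
\EE\big|U_s[\xi^{\otimes j}]\big|^2\leq3^jj!\,|U_s|^2.
\ee
In particular the terms with $j=s$ have mean zero. This includes all the one-body terms. For the remaining terms we use the telescoping bound
\be\label{eq:lip}
|x^{\otimes i}-y^{\otimes i}|\leq i\,n^{(i-1)/2}|x-y|\qquad(x,y\in\cD^n,\ i\geq1).
\ee

Suppose first that $2\leq j<s$. By \eqref{eq:chaosU}, subtracting $\mu(0)^{\otimes(s-j)}$ from $\sigma^{\otimes(s-j)}$ does not change the mean of the term. By Cauchy--Schwarz, \eqref{eq:lip} and \eqref{eq:U}, this mean is at most
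\[
C|U_s|\,n^{(s-j-1)/2}\delta(0)\leq C\sqrt{\kappa/n}\;\delta(0).
\]

Now suppose that $1=j<s$. Write $\xi=\sum_{l\geq1}\xi^{(l)}$, where $\xi^{(l)}_i=\xi_i$ if $2^{-l}<\tau_i\leq2^{1-l}$ and $\xi^{(l)}_i=0$ otherwise. Then $\EE[\xi^{(l)}\mid\cF_{2^{-l}}]=0$. Each site belongs to the $l$-th group with probability $2^{-l}$, so Lemma \ref{lem:chaos} gives $\EE|U_s[\xi^{(l)}]|^2\leq3\cdot2^{-l}|U_s|^2$. Therefore
\begin{align*}
\EE\big\langle U_s[\xi^{(l)}],\sigma^{\otimes(s-1)}\big\rangle
&=\EE\big\langle U_s[\xi^{(l)}],\sigma^{\otimes(s-1)}-\mu(2^{-l})^{\otimes(s-1)}\big\rangle\\
&\leq C\,2^{-l/2}|U_s|\,n^{(s-2)/2}\delta(2^{-l})
\leq C\sqrt\kappa\;2^{-l/2}\delta(2^{-l}).
\end{align*}
We may sum over $l$ inside the expectation, since the terms are bounded and at most $n$ of them are non-zero. Inserting these bounds in \eqref{eq:expand} proves the lemma.
\end{proof}

\subsection{Summing over scales: proof of Theorem \ref{thm:main}}

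We first prove a more precise bound, which will also be used for Theorem \ref{thm:regular}.

\begin{proposition}\label{prop:refined}
We have $\log Z-\Psi\leq C\sqrt{n\kappa}$. Moreover, for every admissible $\nu$,
\be\label{eq:refined}
\log Z-\Psi\leq C\big(\kappa+\sqrt{\kappa\nu}\,\log(e+n/\nu)\big),
\ee
where the second term is read as $0$ if $\nu=0$.
\end{proposition}

\begin{proof}
The first bound follows from \eqref{eq:basic}, Lemma \ref{lem:energy} and $\delta(t)\leq\sqrt n$. For the second, Lemma \ref{lem:stability} and $\delta(t)\leq\sqrt n$ give
\[
\frac{\delta(0)}{\sqrt n}\leq\sqrt{2\gamma}+\sqrt\nu,\qquad
2^{-l/2}\delta(2^{-l})\leq2^{-l/2}\sqrt{2\gamma}+\min\big(\sqrt{6\nu},\,2^{-l/2}\sqrt n\big).
\]
For $\nu>0$, use the first entry of the minimum when $l\leq\log_2(1+n/\nu)$ and the second entry otherwise. The minima then sum to at most $C\sqrt\nu\log(e+n/\nu)$. By \eqref{eq:basic} and Lemma \ref{lem:energy},
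\[
\log Z-\Psi\leq C\sqrt{\kappa\gamma}-\gamma+C\sqrt{\kappa\nu}\,\log(e+n/\nu).
\]
Finally, $C\sqrt{\kappa\gamma}-\gamma\leq C^2\kappa/4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Define $R$ by $\langle y,Ry\rangle=k^5\sum_{s=2}^kn^{s-2}|U_s[y]|^2$. By \eqref{eq:U}, $\tr R\leq k^5\kappa$. For $z\in\cD^n$, Cauchy--Schwarz gives
\begin{align*}
u''(z)[y,y]&=\sum_{s=2}^ks(s-1)\big\langle U_s[y],y\otimes z^{\otimes(s-2)}\big\rangle\\
&\leq|y|\sum_{s=2}^ks(s-1)\,n^{(s-2)/2}|U_s[y]|\leq|y|\,\langle y,Ry\rangle^{1/2}.
\end{align*}
Hence $\nu=k^5\kappa$ is admissible. If $\kappa\leq k^{-5}$, the right side is at most $|y|^2$. Then $\nu=0$ is admissible, and \eqref{eq:refined} gives the second claim of the theorem.

For the first claim we may assume $\kappa>0$; put $w=\sqrt{n/\kappa}$. If $w\geq1$, then \eqref{eq:refined} bounds the error by $C\kappa\log(e+w^2)$, and $e+w^2\leq(1+w)^2$. If $w\leq1$, the error is at most $C\sqrt{n\kappa}=C\kappa w\leq2C\kappa\log(1+w)$.
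\end{proof}

\section{Two-block models}

\subsection{Product states: proof of Theorem \ref{thm:twoblock}}\label{sec:product}

For $x,y\in\cM$ we have
\be\label{eq:TQ}
\tr[T\,x\otimes y]=\langle x,y\rangle,\qquad
\tr[Q\,x\otimes y]=\langle x,y^\intercal\rangle.
\ee
Transposition is an isometry of $\cM$ that preserves $\cD$ and the entropy. Transposing the $x_j$ with $j\in B$ therefore turns the function $F$ of one model into that of the other. So the two models have the same $\Psi$, and the first claim follows from Theorem \ref{thm:main}.

For the second claim, put
\[
\tilde F(x)=\sum_iS(x_i)+\frac\beta2\sum_{i,j=1}^nJ_{ij}\langle x_i,x_j\rangle.
\]
This differs from the function $F$ of the \ab-model by at most $\frac\beta2\sum_i|J_{ii}|$. By Theorem \ref{thm:main} it suffices to show that $\max\tilde F=n\Phi_\beta(a,b,c)$.

If all sites in $A$ have the state $v$ and all sites in $B$ have the state $v'$, then $\tilde F=n\phi(v,v')$, where
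\[
\phi(v,v')=\rho S(v)+\rho'S(v')+\tfrac\beta2\big(a\rho^2|v|^2+b\rho'^2|v'|^2+2c\rho\rho'\langle v,v'\rangle\big).
\]
For fixed spectra, $\langle v,v'\rangle$ attains its maximum and its minimum at simultaneously diagonal matrices; see \cite[Appendix A]{BRR}. Hence $\max\phi=\Phi_\beta(a,b,c)$. It remains to prove $\tilde F\leq n\max\phi$.

In case (i), put $w_{ij}=J_{ij}/(nc\rho\rho')$ for $i\in A$ and $j\in B$. This is a probability distribution on $A\times B$ with uniform marginals. If $c=0$, these $J_{ij}$ vanish and we take $w$ uniform instead. Using $2\langle x_i,x_j\rangle\leq|x_i|^2+|x_j|^2$ within the blocks, we obtain
\[
\tilde F(x)\leq n\sum_{i\in A,\,j\in B}w_{ij}\,\phi(x_i,x_j)\leq n\max\phi.
\]

In case (ii), write $x=\bar x+y$, where $\bar x_i$ is the average of $x$ over the block containing $i$. Then $(J-J^0)\bar x=0$ and $J^0y=0$, so
\[
\langle x,Jx\rangle=\langle\bar x,J\bar x\rangle+\langle y,(J-J^0)y\rangle.
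\]
By \eqref{eq:concave}, $\sum_iS(x_i)\leq\sum_iS(\bar x_i)-|y|^2$. Condition (ii) now gives $\tilde F(x)\leq\tilde F(\bar x)\leq n\max\phi$. \qed

\subsection{Regular graphs: proof of Theorem \ref{thm:regular}}

Here $\rho=\frac12$. The matrix $J$ has type $(0,0,c)$, satisfies (i) and has zero diagonal. By Section \ref{sec:product}, $\Psi=n\Phi_\beta(0,0,c)$ for both models. Constants in this proof may depend on $r,\beta,c$.

\emph{Upper bound.} We have $\kappa=\beta^2r^2c^2n/(8D)$. The Hessian of $u$ is $\beta J\otimes1$ for the \ab-model, and is orthogonally conjugate to this for the \wb-model. Since $\lambda\leq1+\lambda^4$ for real $\lambda$, we may take $R$ to be the fourth power of the Hessian. Its trace is $r^2\beta^4\tr J^4$. The number of closed walks of length four from a given vertex is at most $D^2+qD^2$. Hence $\nu=r^2(\beta c/2)^4\cdot2qn/D^2$ is admissible, and \eqref{eq:refined} gives the upper bound.

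\emph{Lower bound.} For a probability vector $p$, let $g(p)=\log\sum_{\alpha=1}^r e^{\beta cp_\alpha/2}$. Maximising over $p'$ in \eqref{eq:Phi} gives
\[
2\Phi_\beta(0,0,c)=\max_p\big(S(p)+g(p)\big).
\]
Fix a maximiser $p$. Its entries are positive, since $g$ is smooth and $S$ has infinite slope at the boundary.

By Jensen's inequality, $Z^\#\geq\sum_\chi e^{-\beta\langle\chi|H^\#|\chi\rangle}$, where $\chi$ runs over the standard basis. We view $\chi$ as a colouring of the sites with $r$ colours. The diagonal entries of both $T_{ij}$ and $Q_{ij}$ are $1$ if $i$ and $j$ have the same colour and $0$ otherwise. Summing over the colours in $B$ gives
\[
Z^\#\geq\sum_{\chi_A}\exp\sum_{j\in B}g(\hat p_j),
\]
where $\hat p_j$ is the empirical distribution of the colours of the neighbours of $j$. Apply the classical variational principle, with the colours in $A$ independent and of law $p$. This gives
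\[
\log Z^\#\geq\tfrac n2\big(S(p)+\EE g(\hat p)\big),
\]
where $\hat p$ is the empirical distribution of $D$ independent samples from $p$. On the simplex, the Hessian of $g$ in a direction $y$ with $\sum_\alpha y_\alpha=0$ is at least $(\beta c/2)^2r^{-1}e^{-\beta|c|/2}|y|^2$. Also $\EE\hat p=p$ and $\EE|\hat p-p|^2=(1-|p|^2)/D$, where $|p|<1$. Hence $\EE g(\hat p)-g(p)$ is at least a positive constant times $1/D$, which proves the lower bound.

\emph{The graph $K_{D,D}$.} Let $(p,p')$ maximise \eqref{eq:Phi}. If $p$ were uniform then so would be $p'$, contrary to the hypothesis. So $\eta=\max_\alpha p_\alpha-\min_\alpha p_\alpha>0$. Regard $p$ and $p'$ as diagonal matrices. For a real orthogonal matrix $O$, let $\omega_O$ be the product state with $OpO^\intercal$ on $A$ and $Op'O^\intercal$ on $B$. By \eqref{eq:TQ}, every $\omega_O$ attains the maximum in \eqref{eq:Psi}, for both models.

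Let $N=\lceil D^{1/3}\rceil$. Choose $O_1,\dots,O_N$ so that the numbers $\theta_l=(O_lpO_l^\intercal)_{11}$ are at least $\eta/N$ apart. Measuring $|e_1\rangle\langle e_1|$ at each site of $A$ in the state $\omega_{O_l}$ gives a binomial count with parameters $D$ and $\theta_l$. By Chebyshev's inequality, this identifies $l$ with error probability at most $\varepsilon=N^2/(\eta^2D)=o(1)$. By Fano's inequality, the mutual information between a uniformly chosen $l$ and the count is at least $(1-\varepsilon)\log N-\log2$.

Let $\bar\omega=\frac1N\sum_l\omega_{O_l}$. By Holevo's bound \cite[Chapter 5]{Wat}, the mutual information is at most $S(\bar\omega)-\frac1N\sum_lS(\omega_{O_l})$. Using $\bar\omega$ in the Gibbs variational principle, we get
\be\label{eq:KDD}
\log Z^\#-\Psi\geq(1-\varepsilon)\log N-\log2\geq\tfrac14\log D
\ee
for large $D$. Since $n=2D$, this completes the proof. \qed

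\subsection{Equality of the free energies: proof of Theorem \ref{thm:equality}}

Assume (2). Label the vertices in order of increasing degree, and let $d_j$ be the number of neighbours of $j$ that precede it. The vertices of degree at most $L$ contribute at most $\sum d_j=|E_L|$ to $\sum_j\sqrt{d_j}$. Any other vertex contributes at most $\deg(j)/\sqrt L$. The coupling in \eqref{eq:bip} equals $cn/(4|E|)$, so Proposition \ref{prop:local} gives
\[
0\leq\frac1n(\log Z^\#-\Psi)\leq\frac{\sqrt3}4\,\beta r|c|\Big(\frac{|E_L|}{|E|}+\frac2{\sqrt L}\Big).
\]
The two models have the same $\Psi$. Taking the limit along the sequence and then letting $L\to\infty$ proves (1).

Now suppose that $|E_L|\geq\varepsilon|E|$ along a subsequence, for some $L$ and $\varepsilon>0$. A greedy choice gives a matching $M\subseteq E_L$ with $|M|\geq|E_L|/(2L)$. Let $\tan\theta=1/(2L)$, so that
\[
\sin2\theta-2L\sin^2\theta=\frac{\cos^2\theta}{2L}\geq\frac1{3L}.
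\]
Put $s_i=\sin^2\theta$ if $i$ is covered by $M$, and $s_i=0$ otherwise.

If $c>0$, consider the vector with $\cos\theta\,e_1\otimes e_1+\sin\theta\,e_2\otimes e_2$ on each edge of $M$ and $e_1$ at all other sites. The expectation of $Q_{ij}$ is $1+\sin2\theta$ on $M$, and at least $1-s_i-s_j$ on the other edges. So $\sum_EQ_{ij}$ has an eigenvalue at least $|E|+|M|/(3L)$, whereas $\sum_ET_{ij}\leq|E|$.

If $c<0$, put $\cos\theta\,e_1\otimes e_2-\sin\theta\,e_2\otimes e_1$ on each edge of $M$, with the first factor in $A$. Put $e_1$ on the rest of $A$ and $e_2$ on the rest of $B$. The expectation of $T_{ij}$ is $-\sin2\theta$ on $M$, and at most $s_i+s_j$ on the other edges. So $\sum_ET_{ij}$ has an eigenvalue at most $-|M|/(3L)$, whereas $\sum_EQ_{ij}\geq0$.

In both cases the two ground-state energies differ by at least $|c|\varepsilon n/(24L^2)$. Since $0\leq\log Z+\beta\lambda_{\min}\leq n\log r$, we get
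\[
\frac1n\big|\log Z^\ab-\log Z^\wb\big|\geq\frac{\beta|c|\varepsilon}{24L^2}-\log r
\]
along the subsequence. Thus (1) fails for large $\beta$. \qed

\section{Optimality and ground states}

\subsection{Extremal examples: proof of Theorem \ref{thm:sharp}}

It suffices to treat $r=2$. Indeed, for $r>2$ we embed $\CC^2$ in $\CC^r$ and extend the interactions by zero. At each site we add $L$ times the projection onto the orthogonal complement of $\CC^2$. This does not change $\kappa$, and as $L\to\infty$ both $\log Z$ and $\Psi$ converge to their values for $r=2$.

For pair interactions, both $\kappa$ and $\log Z-\Psi$ are additive over non-interacting subsystems, and both vanish for isolated sites. We use two building blocks.

The first is a pair of sites with $\beta H=t(2T_{12}-1)$, where $t>0$. It has $\kappa=12t^2$ and $Z=e^{3t}+3e^{-t}$. Write $x_i=\frac12+y_i$. Then $|y_i|^2\leq\frac12$, and $S(x_i)\leq\log2-|y_i|^2$ by Pinsker's inequality. Hence
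\[
F(x)\leq\log4-|y_1|^2-|y_2|^2-2t\langle y_1,y_2\rangle\leq\log4+(t-1)_+,
\]
and so
\[
\log Z-\Psi\geq\log\frac{e^{3t}+3e^{-t}}4-(t-1)_+.
\]
The right side is continuous and positive for $t>0$. It is asymptotic to $\frac32t^2$ as $t\to0$ and to $2t$ as $t\to\infty$. So it is at least a constant times $\min(t^2,t)$. Taking $\lfloor n/2\rfloor$ such pairs with $12t^2\lfloor n/2\rfloor=\kappa$ gives
\be\label{eq:dimers}
\log Z-\Psi\geq c_1\min\big(\kappa,\sqrt{n\kappa}\big)
\ee
with an absolute constant $c_1>0$. This settles the case $\kappa<36$.

The second building block is the \ab-model \eqref{eq:bip} on $K_{D,D}$ with $c=1$ and $\beta=6$. It has $\kappa=36$ for every $D$. The uniform vectors do not maximise \eqref{eq:Phi}, since $2\log2+\frac32<3$. So \eqref{eq:KDD} holds for all $D\geq D_0$, where $D_0\geq3$ is an absolute constant.

Let $\kappa\geq36$. If $n/\kappa\leq D_0$, then \eqref{eq:dimers} is at least $c_1\sqrt{n\kappa/D_0}\geq c_1\cE_n(\kappa)/\sqrt{D_0}$. Otherwise take $N=\lfloor\kappa/36\rfloor\geq\kappa/72$ copies of the second block, with $D=\lfloor n/(2N)\rfloor\geq n/\kappa$. Then
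\[
\log Z-\Psi\geq\frac\kappa{288}\log\frac n\kappa\geq\frac{\cE_n(\kappa)}{288},
\]
which completes the proof. \qed

\subsection{Zero temperature: proof of Theorem \ref{thm:ground}}

As $\beta\to\infty$, we have $\beta^{-1}(\log Z-\Psi)\to\lambda_{\mathrm{prod}}-\lambda_{\min}$. The first bound thus follows from Theorem \ref{thm:main} and $\cE_n(\kappa)\leq\sqrt{n\kappa}$. For the second, note that $\|h_{ij}\|_2\leq r$. Proposition \ref{prop:local} and Cauchy--Schwarz give the bound $\sqrt3\,r\sqrt{n|E|}=\sqrt6\,r|E|/\sqrt D$.

For the example, let $(W_{ij})_{i\in A,j\in B}$ be a $D\times D$ Hadamard matrix. Its entries are $\pm1$ and its operator norm is $\sqrt D$. With Pauli matrices $\sX,\sY,\sZ$, put
\[
-H=\sum_{i\in A,\,j\in B}W_{ij}\sX_i\sX_j+\sqrt D\sum_{i\in A\cup B}\sZ_i.
\]
(The field can be distributed over the edges, whose terms then have norm at most $3$.) In a product state, write $v_i=\langle\sX_i\rangle$. Then $\langle\sZ_i\rangle\leq1-v_i^2/2$, so
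\[
\langle-H\rangle\leq\sqrt D\,|v_A||v_B|+\sqrt D\big(2D-\tfrac12|v_A|^2-\tfrac12|v_B|^2\big)\leq2D^{3/2}.
\]

We compare with a trial state of the kind used in \cite{AGM}. Apply the unitary $\exp\big(-\frac{\mathrm i\theta}2\sum_{i\in A,j\in B}W_{ij}\sY_i\sX_j\big)$ to the state in which every $\sZ_i$ equals $1$. The terms in the exponent commute. A site $i\in A$ is rotated about the $\sY$-axis by the angle $\theta\zeta_i$, where $\zeta_i=\sum_jW_{ij}\sX_j$. In the initial state, $\zeta_i$ is distributed as a sum $\zeta$ of $D$ independent uniform signs. Hence
\[
\langle\sZ_i\rangle=\EE\cos(\theta\zeta)=\cos^D\theta,\qquad
\langle\sX_i\zeta_i\rangle=\EE[\zeta\sin(\theta\zeta)]=D\tan\theta\cos^D\theta.
\]
In the same way $\langle\sZ_j\rangle=\cos^D\theta$ for $j\in B$. Choose $\tan\theta=1/(2\sqrt D)$, so that $\cos^D\theta\geq e^{-1/8}\geq\frac78$. Then
\[
\langle-H\rangle=\big(D^2\tan\theta+2D^{3/2}\big)\cos^D\theta\geq\tfrac{35}{16}D^{3/2}.
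\]
Since $|E|=D^2$, we conclude that $\lambda_{\mathrm{prod}}-\lambda_{\min}\geq\frac3{16}|E|/\sqrt D$. \qed

\appendix

\section{The measurement of Lemma \ref{lem:povm}}\label{sec:app}

The computation is the one behind the variance bound in \cite{HKP}. For a uniformly random rank-one projection $P$ on $\CC^r$, the mean of $P^{\otimes3}$ is the normalised projection onto the symmetric tensors. By Carath\'eodory's theorem, there are finitely many rank-one projections $P_\alpha$ and weights $w_\alpha>0$ with the same mean:
\be\label{eq:design}
\sum_\alpha w_\alpha P_\alpha^{\otimes3}=\frac1{r(r+1)(r+2)}\sum_{\pi\in S_3}T_\pi.
\ee
Here $T_\pi$ permutes the three factors. Taking partial traces gives
\[
\sum_\alpha w_\alpha P_\alpha^{\otimes2}=\frac{1+T_{12}}{r(r+1)},\qquad
\sum_\alpha w_\alpha P_\alpha=\frac1r.
\]
Put $M_\alpha=rw_\alpha P_\alpha$ and $\hat M_\alpha=(r+1)P_\alpha-1$. Then $\sum_\alpha M_\alpha=1$ and $\tr\hat M_\alpha=1$. The left side of \eqref{eq:unbiased} equals $(x+\tr x)-\tr x=x$. For $x\in\cD$ and traceless $v$, \eqref{eq:design} shows that the left side of \eqref{eq:variance} equals
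\[
r(r+1)^2\sum_\alpha w_\alpha\langle P_\alpha,x\rangle\langle P_\alpha,v\rangle^2
=\frac{r+1}{r+2}\big(\tr v^2+2\tr xv^2\big)\leq3|v|^2.
\]
This proves the lemma. \qed

\end{document}
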